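# Continuity of the Phase Transition in the Massive Sine-Gordon EQFT and the Critical Point of the Schwinger Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symmetry-breaking transition of the continuum massive sine-Gordon model is continuous for $4\pi\le\beta^2<6\pi$. For $\beta^2=4\pi$, which is the massive Schwinger model at $\theta=\pi$, we obtain a critical point with no long-range order, infinite susceptibility and no mass gap. The proof approximates the model by a free field that is quantized on small discs, and compares the period of the cosine with the height gap of the free field.

**MSC (2020).** Primary 81T08; Secondary 82B27, 60G60, 60K35

**Keywords.** sine-Gordon model; Schwinger model; continuous phase transition; metric graph Gaussian free field; crossing probabilities

## 1 Introduction

This paper concerns the phase diagram of the two-dimensional massive sine-Gordon Euclidean quantum field theory (EQFT), without ultraviolet cut-off and at arbitrary coupling. There are two results. First, for $4\pi\le\beta^2<6\pi$, the breaking of the symmetry $\varphi\mapsto-\varphi$ can only set in continuously. Second, for $\beta^2=4\pi$, the transition does occur. Together they produce a massless point of the model.

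The formal action is
$$\int \tfrac12|\nabla\varphi|^2+\tfrac{m^2}{2}\varphi^2+z:\!\cos\beta\varphi\!:\,,\qquad z>0 .$$
With this sign of $z$, the mass term favours $\varphi=0$ and the cosine favours $\varphi=\pm\pi/\beta$. For $\beta^2=4\pi$ this is the bosonized form of two-dimensional quantum electrodynamics at $\theta=\pi$, with charge $\sqrt\pi\,m$ and fermion mass proportional to $z$. Coleman [10] predicted a phase transition in 1976, and numerical work finds it to be of second order [9, 23]. The potential has infinitely many inflection points. The GHS and Lebowitz inequalities, which govern the critical point of $\varphi^4$ theory, are therefore not available.

### 1.1 Outline and main results

Put $\delta=1-\beta^2/8\pi$. We use the scale decomposition of [22],
$$G_T=\int_0^T\dot G_t\,dt,\qquad \dot G_t(x)=\frac1{4\pi t}e^{-m^2/t}e^{-t|x|^2/4},\qquad G=G_\infty ,$$
periodized on the torus $\mathbb T_L$ of side $L\in\mathbb N$. Let $W_T$ be Gaussian with covariance $G_T$, and set
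$$\nu^m_L(\mathcal O)=\lim_{T\to\infty}\frac{\mathbb E[\mathcal O(W_T)e^{-V_T(W_T)}]}{\mathbb E[e^{-V_T(W_T)}]},\qquad V_T(\varphi)=zT^{1-\delta}\int_{\mathbb T_L}\cos\beta\varphi .\tag{1.1}$$
We fix $z$ and vary $m$. By scaling, only $z/m^{2\delta}$ matters in infinite volume.

For $x\in\mathbb Z^2$ let $Q_x=x+[0,1)^2$ and
$$S_L^m(x)=\nu_L^m\big(\varphi(Q_0)\varphi(Q_x)\big).$$
We will see that $S^m_L(x)$ is non-negative, bounded uniformly in $L$, and continuous and non-increasing in $m$. By Helly's theorem, every sequence $L\to\infty$ has a subsequence along which $S^m_L(x)$ converges for all $m$ and $x$. Fix any such subsequence and call the limit $S^m(x)$. The order parameter and the susceptibility are
$$M(m)=\limsup_{|x|\to\infty}S^m(x)^{1/2},\qquad \mathcal X(m)=\sup_L\sum_xS_L^m(x).$$

**Theorem 1.1.** *Let $4\pi\le\beta^2<6\pi$ and $z>0$. There is $m_c\in[0,\infty)$, independent of the subsequence, such that $M(m)>0$ for $m<m_c$ and $M(m)=0$ for $m>m_c$. For large $m$, $\mathcal X(m)<\infty$. If $m_c>0$, the following hold.*

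a) ***The order parameter vanishes continuously.*** *We have $M(m_c)=0$, and $M(m)\to0$ as $m\uparrow m_c$.*

b) ***The critical theory is massless.*** *There is $c>0$ such that, for all large powers of two $n$,*
$$\sum_{n/4\le|x|\le n}S^{m_c}(x)\ge c .$$
*Moreover, $\mathcal X(m)\to\infty$ as $m\downarrow m_c$.*

**Theorem 1.2.** *If $\beta^2=4\pi$, then $m_c>0$.*

Thus Coleman's transition is continuous. At the critical coupling the two-point function tends to zero but is not summable, so it does not decay exponentially.

The mechanism is as follows. Let $b=\pi/\beta$, and let $\chi$ be the field with the opposite sign of $z$. By the FKG inequality, $b+\chi$ lies above the ordered phase. If $\psi'$ is a sample of a symmetric phase, then $d=b+\chi-\psi'$ is symmetric about $b$, so the sets $\{d>0\}$ and $\{d<2b\}$ have the same law.

These sets cannot cross each other when $2b/\sqrt2$ is at most the height gap $\sqrt{\pi/2}$ of the free field. This is exactly the condition $\beta^2\ge4\pi$. Hence, with positive probability, the ordered phase lies *below* the symmetric one along a large circuit. This prevents their coexistence.

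**Remark 1.3.** We do not prove exponential decay for every $m>m_c$, and we do not identify critical exponents. Positivity of $m_c$ is proved only for $\beta^2=4\pi$. The condition $\beta^2\ge4\pi$ is essential to the method, while $\beta^2<6\pi$ is used only in Section 4.

**Organization of the article.**

*Part 1 (Section 2): The phase transition.* We introduce the regularization and prove both theorems, assuming a convergence theorem, a non-crossing property and a crossing estimate.

*Part 2 (Sections 3 and 4): The three inputs.* Section 3 proves the two geometric statements. Section 4 identifies the continuum limit.

### 1.2 Related work

Meyer [22] constructs the finite-volume measure for $\beta^2<\frac67 8\pi$ and all couplings, and asks about infinite volume. For the full subcritical range see Dimock and Hurd [11], Pelaič [24], and Bonnefont, Rajamäki and Vargas [7]. Infinite-volume results include those of Gubinelli and Meyer [16] and the log-Sobolev inequalities of Bauerschmidt and Bodineau [5] and Radu [25]. The relation with electrodynamics was established at small coupling by Fröhlich and Seiler [15]. We know of no earlier rigorous result on the order of the transition. For $\varphi^4$ theory the critical point was constructed by McBryan and Rosen [21].

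Several ideas are borrowed.

- Comparing two phases through the level sets of their difference goes back to Sheffield [27].
- The shielding and renormalization of crossing events follow the random-cluster theory of Duminil-Copin, Sidoravicius and Tassion [12, 13].
- Proposition 2.4 adapts the quasi-crossing argument of Köhler-Schindler and Tassion [17].
- The absolute-value FKG inequality is used as in Lammers and Ott [18].
- Section 4 uses the Mayer flow of Brydges and Kennedy [8], in the form of [5].

We also rely on the scaling limits of Aru, Lupu and Sepúlveda [2, 3], and Theorem 1.2 uses the free-fermion formula of Bauerschmidt and Webb [6]. The new ingredients are the regularization of Section 2.1 and the comparison in Lemma 2.8.

### 1.3 Notation and assumptions

- Throughout, $4\pi\le\beta^2<6\pi$. We write $a=2\pi/\beta$, $b=a/2$ and $\ell_*=\sqrt{\pi/2}$. Thus $b\le a/\sqrt2\le\ell_*$.
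- $R(u,v)=[-u,u]\times[-v,v]$ and $\Lambda_n=R(n,n)$. Distances are in the sup norm, except for discs and in Section 4. *Scales* are powers of two.
- $\preceq$ denotes stochastic domination.
- *Absolute* constants depend at most on $\beta$.
- To *glue* increasing events is to intersect boundedly many of their images under lattice symmetries, and to bound the probability below by positive association.

## 2 Continuity of the phase transition

### 2.1 The grain model

Let $h\ll\epsilon$ be negative powers of two. Define $r$ by
$$\big(re^{\gamma_E/2}/2\big)^{\beta^2/4\pi}=z\epsilon^2/2,\tag{2.1}$$
where $\gamma_E$ is Euler's constant. Then $r/\epsilon$ tends to zero as a power of $\epsilon$.

For each $x_i\in\epsilon(\mathbb Z+\frac12)^2$, merge the sites of $h\mathbb Z^2$ in the disc of radius $r$ about $x_i$ into one vertex, called a *grain*. Consider the weight
$$\exp\Big(-\tfrac12\sum_{x\sim y}(\phi_x-\phi_y)^2-\tfrac{m^2h^2}2\sum_x\phi_x^2\Big),\tag{2.2}$$
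with sums over the original lattice. At ordinary vertices we use Lebesgue measure. At grains we sum over $b+a\mathbb Z$, which defines the field $\psi$, or over $a\mathbb Z$, which defines $\chi$. Both fields are extended to the edges by independent Brownian bridges.

The laws of $\psi$ and $\chi$ are $\mu_L$ and $\kappa_L$ on the torus. In a domain $D$ of the metric graph with boundary values $\xi$, they are $\mu_D^\xi$ and $\kappa_D^\xi$. We write $\phi$ for either field, and $\phi(f)=\epsilon^2\sum_if(x_i)\phi_i$ for the sum over grains. A *cluster* is a component of $\{\phi\ne0\}$.

To *explore* some components of a level set is to reveal the field on them. By the strong Markov property [20], the conditional law on the unexplored domain is of the same form, with the revealed boundary values.

**Lemma 2.1.**

a) *Both fields are positively associated and increase with the boundary values. Moreover, $\mu_L\preceq b+\kappa_L$, and $\mu_D^\xi\preceq b+\kappa_D^0$ if $\xi\le b$.*

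b) *On the torus, or with zero boundary values, $|\phi|$ is positively associated and decreases with $m$. Given $|\phi|$ outside a subdomain $D$, it dominates the modulus of the field with zero boundary values in $D$. Given $|\phi|$, the signs of the clusters are independent and fair.*

c) *On the torus, or with boundary values $b$, the conditional law of $|\psi-b|$ given its values outside $D$ dominates its law under $\mu^b_D$. Given $|\psi-b|$, each component of $\{\psi\neq b\}$ has $\psi<b$ with probability at least $\frac12$.*

d) *On the torus, or with zero boundary values, the Laplace transform of a linear functional of $\chi$ is at most its value under the Gaussian weight (2.2).*

e) *If $U\subset D'\subset D$, the total variation distance between $\mu_D^0$ and $\mu_{D'}^0$ on $U$ is at most $\mu_D^0(U\leftrightarrow D\setminus D')$. The same holds for $\kappa$.*

*Proof.* By subdividing edges, it suffices to check a)–c) at finitely many points.

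Part a) is the FKG inequality. For its last claim, note that $\psi-b$ has the grain values of $\chi$ and a negative external field.

In b) and c), the signs given the moduli form a ferromagnetic Ising model. Its external field is zero in b), and non-negative for $b-\psi$. By Griffiths' inequalities its partition function is log-supermodular in the moduli. The moduli therefore satisfy the FKG lattice condition, and zero boundary moduli are the minimal ones. The statements on signs follow by reflecting the field on one component.

For d), complete the square. By Poisson summation, a Gaussian sum over a shifted lattice is at most the unshifted sum.

For e), explore the clusters of the larger field that meet $D\setminus D'$, edge by edge. At each step sample both moduli from a monotone coupling of their conditional laws, as in [1]. At the end the larger modulus vanishes on the boundary of the unexplored set, and hence so does the smaller. The two fields can then be taken equal on that set. ∎

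### 2.2 Three inputs

Let $\bar\nu_L^m$ be defined by (1.1) with $-z$ in place of $z$. Let $\bar\nu^m_\Lambda$ be the analogous measure on $\mathbb R^2$, with the interaction restricted to a disc $\Lambda$. Test functions are bounded and Riemann integrable.

**Proposition 2.2 (Continuum limit).**

a) *These measures exist. As $h\to0$ and then $\epsilon\to0$, the Laplace transforms of $\psi(f)$ under $\mu_L$ and of $\chi(f)$ under $\kappa_L$ converge to those of $\varphi(f)$ under $\nu^m_L$ and $\bar\nu_L^m$. The limits are continuous in $m$.*

b) *There is $m_1$ such that, for $m\ge m_1$ and all $L$, the variance of $\varphi(f)$ under either limit lies between $\frac12(f,Gf)$ and $\frac32(f,Gf)$.*

c) *If $\operatorname{supp}f\subset\Lambda_n\subset\Lambda$, the limiting variance of $\chi(f)$ under $\kappa^0_{\Lambda_n}$ is at most $\bar\nu^m_\Lambda(\varphi(f)^2)$.*

Call two paths *$\gamma$-linked* if both have diameter at least $\gamma$, every endpoint of either is at distance at least $\gamma$ from the other path, and their algebraic intersection number is non-zero. A closed path has no endpoints.

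**Proposition 2.3 (Non-crossing).** *Fix $\epsilon,\gamma>0$, a box, and $0<t\le\ell_*$. Let $\chi,\psi'$ be independent, with zero boundary values in the box. Let $\phi$ be $\chi$, $\psi'$ or $(b+\chi-\psi')/\sqrt2$, and suppose no possible grain value of $\phi$ lies in $(0,t)$. Then, as $h\to0$, the probability tends to zero that $\{\phi>0\}$ and $\{\phi<t\}$ contain $\gamma$-linked paths at distance at least $\gamma$ from the boundary.*

Let $\om$-free notation be fixed as follows. For a random union $\omega$ of edges of $h\mathbb Z^2$ or of its dual:

- $\mathcal D(n)$ is the event that $\omega$ contains a path of diameter at least $n$ meeting $\Lambda_n$;
- $\mathcal H(n)$ is the event that $\omega$ crosses $R(2n,n)$ horizontally;
- $\mathcal O(n)$ is the event that $\omega$ contains a circuit in $\Lambda_{2n}$ surrounding $\Lambda_n$.

Unless stated otherwise, $\omega$ consists of the edges on which the field does not vanish. Let $\Sigma$ be the symmetry group of $\epsilon\mathbb Z^2$.

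**Proposition 2.4 (Long crossings).** *There is an absolute power of two $J\geq 2^{20}$, and for each $p>0$ there are $c(p),\eta(p)>0$, with the following property. Let $P_0,\dots,P_J$ be positively associated laws such that*
$$P_{j+1}(\sigma E)\ge P_j(E)-\eta(p)\tag{2.3}$$
*for all increasing $E$ depending on $\Lambda_{Jn}$ and all $\sigma\in\Sigma$ with $|\sigma0|\le Jn$. Suppose $P_0(\mathcal D(n))\ge p$. Suppose also that, for some scale $s_0\in[J\epsilon,n/J]$, one of the following holds:*

i) $P_0(\mathcal H(s_0))\ge p$;

ii) $P_j(\Lambda_{s_0}\leftrightarrow\partial\Lambda_{n/J})\le\eta(p)$ *for all $j$.*

*Then $P_J(\mathcal H(n))\ge c(p)$.*

The following lemma, proved in Section 3.3, verifies i). A *cut* for a function $d$ is a dual path such that every edge it crosses contains a point with $d\le0$.

**Lemma 2.5.** *For small cut-offs, $\mathcal H(J\epsilon)$ has probability at least an absolute constant, both for the clusters of $\psi$ or $\chi$ and for the cuts of $b+\chi-\psi'$. Here the fields live on a torus, or have zero boundary values in a box containing $\Lambda_{4J\epsilon}$.*

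From now on, probabilities and expectations denote their limits as $h\to0$ and then $\epsilon\to0$, along fixed ultrafilters. Each argument is carried out at small fixed cut-offs and then passed to this limit.

Set $K=64J$. Let $\mathcal B(n)$ be the event that $\{\phi\ne0\}\cap\Lambda_{Kn}$ contains a path of diameter at least $n$. Define
$$g(n)=\mu^0_{\Lambda_{Kn}}(\mathcal B(n)),\qquad \rho(n)=\kappa^0_{\Lambda_{Kn}}(\mathcal B(n)),$$
and let $g_L(n),\rho_L(n)$ be the corresponding probabilities on the torus. Lemma 2.1 b) gives $g\le g_L$ and $\rho\le\rho_L$.

### 2.3 Clusters and correlations

**Lemma 2.6.** *Let $m$ range over a compact set $I\subset(0,\infty)$, and let $\mathbb P$ be $\mu_L$ or $\kappa_L$. For $R\ge2$ and $5R\le|x|\le L/4$,*
$$c_R\,\mathbb P(\Lambda_R\leftrightarrow x+\Lambda_R)\le\mathbb E[\phi(Q_0)\phi(Q_x)]\le C\,\mathbb P(Q_0\leftrightarrow Q_x)^{1/2}.\tag{2.4}$$
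*For $n\ge64$ and $L\ge4Kn$,*
$$\mathbb P(\mathcal B(n))\le C\sum_{n/4\le|x|\le n}\mathbb E[\phi(Q_0)\phi(Q_x)].\tag{2.5}$$
*The constants depend only on $I,z,\beta$ and, where indicated, $R$.*

*Proof.* For a cluster $\mathcal C$ and a square $q$, let $M_{\mathcal C}(q)=\epsilon^2\sum_{i\in\mathcal C\cap q}|\phi_i|$. Independence of the signs gives
$$\mathbb E[\phi(q)\phi(q')]=\mathbb E\sum_{\mathcal C}M_{\mathcal C}(q)M_{\mathcal C}(q'),\qquad \mathbb E\Big(\sum_{\mathcal C}M_{\mathcal C}(q)^2\Big)^2\le\mathbb E\phi(q)^4 .$$
The first expression is non-negative. It is the mean of an increasing function of $|\phi|$, so it is non-increasing in $m$. By symmetry and Lemma 2.1 a), d), a square of side $s\le1$ satisfies
$$\mathbb E\phi(q)^4\le C\big(s^4\log(e/s)\big)^2 .$$
The upper bound in (2.4) now follows from Cauchy–Schwarz.

Monotonicity in $m$ and Proposition 2.2 b) give $\mathbb E\phi(Q_0)^2\ge c$. Divide $Q_0$ into squares of side $s$. Pairs at distance at most $10s$ contribute $O(s^2\log(1/s))$. So for a fixed small $s$ there is a more distant pair with $\mathbb E[\phi(q)\phi(q')]\ge c$.

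Let $Y^2=\sum M_{\mathcal C}(q)^2$, summed over the clusters that reach distance $10s$ from $q$. By Cauchy–Schwarz and translation invariance, $\mathbb EY^2\ge c$. Also $\mathbb EY^4\le C$. Hence $\mathbb EY\ge c$ and $\mathbb P(Y>0)\ge c$.

Proposition 2.4, with all $P_j=\mathbb P$, now gives $\mathbb P(\mathcal H(s))\ge c$. By gluing, with probability $c_R$ there is a circuit around $q$ within distance $10s$ that is connected to a circuit realizing $\mathcal O(R)$.

Let $Z_0$ be the sum of $\epsilon^2|\phi_i|$ over the grains of $Q_0$ connected to a circuit realizing $\mathcal O(R)$, and let $Z_x$ be its translate. The mass of the clusters counted in $Y$ is increasing in $|\phi|$ and at least $Y$. Positive association therefore gives $\mathbb EZ_0\ge c_R$. On $\{\Lambda_R\leftrightarrow x+\Lambda_R\}$, all grains counted in $Z_0$ and $Z_x$ lie in one cluster. Positive association then gives the lower bound in (2.4).

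On $\mathcal B(n)$, at least $cn^2$ pairs of unit squares in $\Lambda_{2Kn}$, at mutual distance between $n/4$ and $n$, are connected. Taking expectations and using (2.4) proves (2.5). ∎

**Lemma 2.7.** *There is an absolute $K_2$ with the following property. Suppose $g(n)\ge p$, and put $s=K_2n$. Then, given $|\psi|$ outside $\Lambda_{3s}\setminus\Lambda_{s/2}$, the event $\mathcal O(s)$ has conditional probability at least $c'(p)>0$. The same holds for $\rho$ and $\chi$.*

*Proof.* By a union bound, some translate of $\mathcal D(n)$ has probability at least $cp$. Apply Proposition 2.4 with $P_j=\mu^0_{\Lambda_{(2K+jJ)n}}$. Lemma 2.1 b) gives (2.3) without error, and Lemma 2.5 gives i). Finally, glue translates of $\mathcal H(n)$ inside the annulus, using Lemma 2.1 b) again. ∎

### 2.4 Comparison with zero boundary values

Let $\mathcal P(n)$ be the event that $\{\psi>0\}\cap\Lambda_{2n}$ contains a path of diameter at least $n$. Let $\mathcal G(n)$ be the event that $\{\psi>b\}\cap\Lambda_{Kn}$ contains no such path. By Lemma 2.1 a), $\mathcal G(n)$ fails with probability at most $\rho_L(n)$ on the torus, and at most $\rho(n)$ under $\mu^b_{\Lambda_{Kn}}$.

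**Lemma 2.8.** *There are absolute constants $\eta_0,C_0>0$ such that, if $g(n),\rho(n)\le\eta_0$, then*
$$\sup_\xi\ \mu^\xi_{\Lambda_{Kn}}\big(\mathcal P(n)\cap\mathcal G(n)\big)\le C_0\,g(n).$$

*Proof.* Take independent fields $\psi\sim\mu^\xi_{\Lambda_{Kn}}$, $\psi'\sim\mu^0_{\Lambda_{Kn}}$ and $\chi\sim\kappa^0_{\Lambda_{Kn}}$. Put $d=b+\chi-\psi'$ and $A=\Lambda_{16n}\setminus\Lambda_{8n}$.

*A short cut.* The grain values of $d$ lie in $a\mathbb Z$, and $a/\sqrt2\le\ell_*$. By Proposition 2.3, the following two events are disjoint in the limit:

- $\{d>0\}$ crosses $R(2n,n)$ horizontally;
- $\{d<a\}$ crosses $R(n,2n)$ vertically.

Changing the signs of $\chi$ and $\psi'$ maps $d$ to $a-d$. Combined with a rotation, this shows that the two events have equal probability, which is thus at most $\frac12$. By planar duality, the cuts of $d$ realize $\mathcal D(2n)$ with probability at least $\frac12$.

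*A cut circuit.* The cuts are positively associated by Lemma 2.1 a). Let $\sigma\in\Sigma$ satisfy $|\sigma0|\le2Jn$. By Lemma 2.1 e), replacing the domain by $\sigma\Lambda_{Kn/2}$ changes the law of $(\chi,\psi')$ on $\Lambda_{4Jn}$ by at most $2\eta_0$. Hence (2.3) holds, with all $P_j$ equal and error $4\eta_0$. If $\eta_0$ is small, Proposition 2.4, Lemma 2.5 and gluing give a cut circuit for $d$ around $A$ with probability at least an absolute $c_0>0$. We take $\eta_0\le c_0/2$.

*Conditioning on $\psi$.* Reveal $\psi$ in $\Lambda_{2n}$, and explore the components of $\{\psi>b\}$ that meet $\Lambda_{2n}$ or $\partial\Lambda_{Kn}$. The unexplored domain $D$ has boundary values at most $b$. Let
$$\mathcal G'=\{D\supset\Lambda_{(K-1)n}\setminus\Lambda_{3n}\}.$$
This event contains $\mathcal G(n)$. Both $\mathcal G'$ and $\mathcal P(n)$ are determined by the exploration.

Conditionally, $\psi$ is dominated in $D$ by $b+\kappa_D^0$. On $\mathcal G'$, the laws $\kappa_D^0$ and $\kappa^0_{\Lambda_{Kn}}$ differ on $A$ by at most $\rho(n)$. Let $\mathcal F$ be the event that $\psi-\psi'$ has a cut circuit around $A$. We obtain
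$$\mathbb P(\psi\in\mathcal P(n),\ \mathcal F)\ge\tfrac{c_0}2\,\mu^\xi_{\Lambda_{Kn}}(\mathcal P(n)\cap\mathcal G(n)).$$

*Conditioning from outside.* Now reveal both $\psi$ and $\psi'$ outside $\Lambda_{17n}$, and explore the components of $\{\psi>\psi'\}$ attached to that region. On $\mathcal F$ the exploration avoids $\Lambda_{2n}$. The boundary values of the unexplored domain satisfy $\psi\le\psi'$. Since $\mathcal P(n)$ is increasing,
$$\mathbb P(\psi\in\mathcal P(n),\ \mathcal F)\le\mathbb P(\psi'\in\mathcal P(n))\le g(n).$$
The lemma follows with $C_0=2/c_0$. ∎

Put $K_1=8K$. A positive path of diameter $K_1n$ realizes two translates of $\mathcal P(n)$ by vectors of $n\mathbb Z^2$, whose boxes $\Lambda_{Kn}$ are disjoint. Apply Lemma 2.8 in each box, conditionally on the outside, and sum over positions and signs. If $g(n),\rho_L(n)\le\eta_0$ and $L\geq 4KK_1n$, this gives
$$g_L(K_1n)\le C_1\big(g(n)^2+\rho_L(n)\big)$$
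with an absolute $C_1\ge1$.

Fix $\eta\le\eta_0$ with $(C_0+C_1+1)\eta\le\frac14$. Suppose $g(n)\le\eta$, and $\rho_L(K_1^in)\le\varepsilon\le\eta/2C_1$ for $0\le i<j$. Since $g\le g_L$, induction yields, for $L\ge 4KK_1^jn$,
$$g_L(K_1^jn)\le4^{-j}+2C_1\varepsilon .\tag{2.6}$$

### 2.5 A criterion for long-range order

Consider the condition
$$\mu^0_{\Lambda_{4J^2N}}(\mathcal H(N))\ge1-\eta_1,\tag{2.7}$$
where $\eta_1>0$ is a small absolute constant. If it holds for some $m$, it holds for all smaller $m$.

Call $y\in N\mathbb Z^2$ open if $\mathcal H(N)$ and its rotation both occur around $y$. The crossings at neighbouring open sites are connected. Under (2.7), Lemma 2.1 b) shows that a site is open with probability at least $1-2\eta_1$, given the states of all sites beyond a fixed distance. For small $\eta_1$, by [19], the open sites dominate Bernoulli percolation of density close to one. Any two sites are then connected with probability at least $\frac12$. By (2.4), for large $L$ and uniformly in $m\in I$,
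$$\text{(2.7)}\ \Longrightarrow\ S_L^m(x)\ge c_N>0\quad\text{for }20N\le|x|\le L/4 .\tag{2.8}$$

Let $\mathcal E(N)$ be the event that $\{|\psi-b|>b\}$ contains a circuit in $\Lambda_{2N}$ surrounding $\Lambda_N$. On such a circuit, either $\psi<0$ throughout or $\psi>2b$ throughout.

**Lemma 2.9.** *There are absolute $K_3,c_2>0$ with the following property. If (2.7) fails at scale $N$, and $g(s)>\eta$ for all scales $s\in[N/K_3,64N]$, then*
$$\mu^b_{\Lambda_{500N}}(\mathcal E(N))\ge c_2 .$$

*Proof.* Apply Proposition 2.4 at scale $2N$ to the dual of $\omega$, with $P_j=\mu^0_{\Lambda_{(4J^2-2jJ)N}}$. Failure of (2.7) gives $P_0(\mathcal D(2N))\ge\eta_1$. Shrinking the domain favours dual paths, so (2.3) holds without error.

By Lemma 2.7, each of the disjoint annuli at scales $8^iK_2N/K_3$ blocks dual paths with conditional probability at least $c'(\eta)$. So ii) holds with $s_0=K_2N/K_3$ if $K_3$ is large. After gluing, a dual circuit around $\Lambda_{16N}\setminus\Lambda_{8N}$ has probability at least $c$ under $\mu^0_{\Lambda_{1000N}}$.

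Given this circuit, Lemma 2.7 shows that $\mathcal O(N)\cap\mathcal O(64N)$ has probability at least $c'(\eta)^2$. The two circuits lie in different clusters. So, with probability at least $c$, the inner one is negative and the outer one is positive.

Explore the components of $\{\psi<b\}$ that meet the complement of $\Lambda_{500N}$. By Proposition 2.3 with $t=b$, the outer positive circuit prevents them from reaching $\Lambda_{32N}$, up to an event of vanishing probability. The unexplored domain has boundary values at least $b$.

By Lemma 2.1 a), there is therefore a domain $\Lambda_{32N}\subset D\subset\Lambda_{500N}$ in which the inner negative circuit has $\mu_D^b$-probability at least $c$. This event implies $\mathcal E(N)$, which is increasing in $|\psi-b|$. Lemma 2.1 c) concludes the proof. ∎

### 2.6 Proof of Theorem 1.1

Let $m_c$ be the supremum of those $m$ for which (2.7) holds at some scale $N\ge1$, or $0$ if there are none. By (2.8), $M(m)>0$ for $m<m_c$. Proposition 2.2 b) with $f=1$ gives $\mathcal X(m)<\infty$ for $m\ge m_1$. In particular $m_c\le m_1$.

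Fix a compact interval $I=[m_-,m_+]\subset(0,\infty)$. Pass to a further subsequence in $L$ along which the two-point function of $\kappa_L$ converges at $m_-$. The limit is non-negative, and its sum is at most $m_-^{-2}$ by Lemma 2.1 d). From (2.5) and monotonicity in $m$,
$$\lim_{n\to\infty}\ \limsup_{L\to\infty}\ \sup_{m\in I}\rho_L(n)=0 .\tag{2.9}$$

*Claim.* For every $\varepsilon>0$ there are $N_\varepsilon$ and $L_\varepsilon$ with the following property. If $m\in I$ and (2.7) fails at all scales up to $N_\varepsilon$, then
$$S_L^m(x)\le C\varepsilon^{1/2}\qquad\text{for }L\ge L_\varepsilon\text{ in the subsequence and }2N_\varepsilon\le|x|\le L/4 .\tag{2.10}$$

By (2.4), it suffices to bound $\mu_L(\Lambda_1\leftrightarrow\partial\Lambda_{N_\varepsilon})$ by $\varepsilon$. Choose $j$ with $4^{-j}+(1-c_2)^j\le\varepsilon/4$, and then $\varepsilon'\ll\min(\varepsilon,\eta)/j$. By (2.9), there is $n_*$ such that $\rho_L(n)\le\varepsilon'$ for each $n\ge n_*$, once $L$ is large depending only on $n$. Put
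$$N_i=2^{10i}K_3n_*\quad(1\le i\le j),\qquad N_\varepsilon=128K_1^jN_j .$$

If $g(s)\le\eta$ at some scale $s\in[n_*,64N_j]$, the bound follows from (2.6).

Otherwise Lemma 2.9 applies at each $N_i$. Reveal $|\psi-b|$ from the outside inwards. By Lemma 2.1 c), the probability that no $\mathcal E(N_i)$ occurs is at most $(1-c_2)^j$. A circuit with $\psi>2b$ at scale $N_i$ has probability at most $\rho_L(N_i)$. So, except with probability $(1-c_2)^j+j\varepsilon'$, a negative circuit blocks all positive paths from $\Lambda_1$ to $\partial\Lambda_{N_\varepsilon}$. Sign symmetry proves the claim.

The claim gives $M(m)=0$ for $m>m_c$. From now on let $m_c>0$, and take $I$ with $m_c$ in its interior.

*Part a).* The bound (2.10) holds for all $m\in(m_c,m_+]$ with the same constants. Let $m\downarrow m_c$ at fixed $L$ and use Proposition 2.2 a). Then (2.10) holds at $m_c$, so $M(m_c)=0$.

Suppose (2.7) held at a scale $N\le N_\varepsilon$ along a sequence $m\uparrow m_c$. Then (2.8) would pass to the limit and contradict $M(m_c)=0$. Hence (2.10) also holds for $m<m_c$ close to $m_c$. Thus $M(m)\to0$.

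*Part b).* By (2.9), there is $n_0\geq 64$ such that, for every $n\ge n_0$, the bound $\sup_{m\in I}\rho_L(n)\le\eta/2C_1$ holds for large $L$. Let $m\in[m_-,m_c)$ and suppose $g(n)\le\eta$ for some $n\ge n_0$. Then (2.6) and (2.9) give $\limsup_Lg_L(K_1^jn)\to0$ as $j\to\infty$. This forces $M(m)=0$, a contradiction.

Therefore $g_L(n)\ge g(n)>\eta$ for all $n\ge n_0$. By (2.5),
$$\sum_{n/4\le|x|\le n}S_L^m(x)\ge c\qquad(n\ge n_0,\ L\ge4Kn),$$
uniformly in $m\in[m_-,m_c)$. Let $m\uparrow m_c$ and then $L\to\infty$. This gives the stated lower bound, and also $\mathcal X(m_c)=\infty$. Finally, $\mathcal X$ is a supremum of continuous functions, so $\mathcal X(m)\to\infty$ as $m\downarrow m_c$. ∎

### 2.7 Proof of Theorem 1.2

We use the following consequence of [6, Sections 1.1 and 1.2]. For $\beta^2=4\pi$, every $m>0$ and every $f\in C_c^\infty(\mathbb R^2)$,
$$\lim_{\Lambda\uparrow\mathbb R^2}\bar\nu_\Lambda^m(\varphi(f)^2)\le Cz^{-2}\|f\|_2^2 .\tag{2.11}$$
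Indeed, the left side increases as $m\downarrow0$. Its limit is bounded there by the Fourier multiplier $\mu^{-2}F(|p|/\mu)$, where $\mu$ is a fixed multiple of $z$ and $F$ is an explicit bounded function.

Take a large scale $n$ and put $N=K_3n$. All domains below lie in $\Lambda_{Rn}$ for an absolute $R$. Choose a smooth $f\ge0$ supported in $\Lambda_{n/4}$, with $\int f=1$ and $\|f\|_2\le C/n$. Write $o(1)$ for quantities that vanish as first $m\to0$ and then $n\to\infty$. By (2.11), Proposition 2.2 c) and Lemma 2.1 b),
$$\kappa_D^0(\chi(f)^2)=o(1).\tag{2.12}$$

Shifting the field by $b$ shows that $\mu_D^b$ is the law $b+\kappa_D^0$ tilted by
$$Z=\exp\Big(-m^2bh^2\sum_{x\in D}\phi_x\Big).$$
Likewise $\kappa_D^b$ is the law $b+\mu_D^0$ tilted by $Z$. By symmetry and Lemma 2.1 a), d), both untilted laws satisfy $\mathbb EZ\ge1$ and $\mathbb EZ^2\le e^{Cm^2(Rn)^2}$. So the tilts change the laws by $o(1)$ in total variation.

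We first show that $\rho(s)\le\eta$ for all scales $s\in[n,64N]$. Otherwise, put $s'=K_2s$. By Lemma 2.7, $\chi$ has a positive circuit at scale $s'$ with probability at least $c$ under $\kappa^0_{\Lambda_{8s'}}$. Explore $\{\chi<b\}$ from outside $\Lambda_{4s'}$ and apply Proposition 2.3. With probability at least $c$, we obtain a domain containing $\operatorname{supp}f$ with boundary values at least $b$. Since $\mu_D^0$ is symmetric, the conditional probability of $\chi(f)\ge b/2$ is at least $\frac12-o(1)$. This contradicts (2.12).

Next consider $\mu_D^b$, with $D=\Lambda_{Ks}$, or with $D=\Lambda_{500N}$ and $s=N$. By (2.12), $\psi(f)>0$ with probability $1-o(1)$. Explore the positive clusters from outside $\Lambda_{2s}$. If they miss $\Lambda_{s/2}$, then $\psi(f)\le0$ has conditional probability at least $\frac12$. Hence a positive path crosses $\Lambda_{2s}\setminus\Lambda_{s/2}$ with probability $1-o(1)$. This has two consequences.

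- $\mathcal P(s)\cap\mathcal G(s)$ has probability at least $1-\eta-o(1)$. Lemma 2.8 then forces $g(s)>\eta$ for all $s\in[n,64N]$.
- A negative circuit at scale $N$ has probability $o(1)$. By Lemma 2.1 c), so does $\mathcal E(N)$.

By Lemma 2.9, (2.7) holds for large $n$ and small $m$. ∎

## 3 Details for the crossing estimates

### 3.1 The non-crossing property

Let $\Phi_h$ be the massless metric graph free field with zero boundary values in a bounded simply connected domain. Couple it to converge to the continuum field $\Phi$. The latter carries nested $\mathrm{CLE}_4$ loops. They are simple, disjoint and do not touch the boundary, and their labels change by $\pm\ell_*$ at each generation.

We use the following results of [2, Proposition 4.7] and [3, Theorem 3 and Section 3]. Convergence is in probability, in the Hausdorff metric.

1. The sign clusters of $\Phi_h$, ordered by decreasing diameter, converge together with their signs. A positive limit cluster is the closed interior of a loop stepping from $0$ to $\ell_*$, minus the interiors of the outermost loops within it that step back to $0$. Negative clusters are described symmetrically. Only finitely many clusters exceed a given diameter.
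2. The component of $\{\Phi_h<\ell_*\}$ containing the boundary converges to the first passage set. This is the closed domain minus the interiors of the outermost loops with label $\ell_*$.

*Proof of Proposition 2.3.* The grain values are tight as $h\to0$, so we may fix them. Then $\phi$ is a massive free field with prescribed values on the grains, up to a deterministic shift.

*Contiguity.* On a set at positive distance from the grains and the boundary, the law of $\phi$ is contiguous to that of $\Phi_h$. To see this, decompose each field on a slightly larger set into a zero-boundary field and a harmonic part. The harmonic part acts as a Cameron–Martin shift of tight norm. The mass contributes the density $\exp(-\frac{m^2}2\int:\!\Phi_h^2\!:)$, which is bounded in $L^2$.

The same argument applies near a short arc of a grain with value zero. There we compare with $\Phi_h$ in a half-annulus sharing that arc.

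*The reference field.* Apply result 1 inside each hole of the set in result 2. This identifies the limits of the remaining components of $\{\Phi_h<\ell_*\}$. Each is the closed interior of a loop stepping from $\ell_*$ to $0$, minus the interiors of the outermost loops stepping back.

Thus a limit component of $\{\Phi_h>0\}$ and one of $\{\Phi_h<\ell_*\}$ always lie on opposite closed sides of a simple loop. By the Schoenflies theorem, paths close to these components can be made disjoint by arbitrarily small deformations. Only finitely many components are macroscopic. So for each $\gamma'>0$, the probability of $\gamma'$-linked paths in these two sets tends to zero. As $t\le\ell_*$, the same holds for $\{\Phi_h>0\}$ and $\{\Phi_h<t\}$.

*Paths near grains.* Call a grain *low* if its value is at most $0$, and *high* if it is at least $t$. Macroscopic sign clusters of $\Phi_h$ stay away from the boundary, by result 1. Hence the probability that a positive path of diameter $\gamma$ comes within $3\gamma'$ of a low grain tends to zero, as $h\to0$ and then $\gamma'\to0$. For value zero this follows from contiguity, and for negative values from monotonicity. Applied to $t-\phi$, the same argument keeps the paths of $\{\phi<t\}$ away from high grains.

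*Conclusion.* Take $\gamma'\ll\gamma$ and work outside these exceptional events. Let $P\subset\{\phi>0\}$ and $P'\subset\{\phi<t\}$ be $\gamma$-linked. Cut $P$ at points within $2\gamma'$ of high grains. Do this so that each piece either stays within $2\gamma'$ of a high grain or stays at distance at least $\gamma'$ from all grains. Cut $P'$ likewise near low grains.

All cut points are at distance at least $\gamma'$ from the other path, and pieces of the first kind do not meet it. The intersection number is additive. So two pieces of the second kind have non-zero intersection number, and they are $\gamma'$-linked. By contiguity, this has vanishing probability. ∎

### 3.2 Long crossings

*Proof of Proposition 2.4.* By (2.3), each gluing raises the index $j$ by one. The inductions below always return to the same index, so only an absolute number of indices is used. The error $\eta(p)$ is chosen last, smaller than all other constants. All translations are multiples of $\epsilon$ because $J$ is large.

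Call a scale $s$ *good* if $P_{J-2}(\mathcal H(8s))\ge c_3$, where $c_3=c_3(p)$ is chosen small.

*Step 1: straight arms.* Let $\mathcal A(t)$ be the event of a vertical crossing of $R(9t/8,t)$ whose endpoints both have abscissa at most $t/200$ in absolute value. Suppose $\mathcal D(8t)$ has probability at least $q$. We show that, with probability $c(q)$, either $\mathcal A(t)$ occurs or the strip of height $2t$ is crossed horizontally over length $32t$.

Put $\alpha=2^{-12}$. Stop a path when its diameter reaches $(2+\alpha)t$. Up to rotation, it contains a vertical crossing, of width at most $(2+\alpha)t$, of a strip of height $2t$ bounded by lines in $\alpha t\mathbb Z$.

Let $x_0,x_1$ be the abscissae of its endpoints, and let $\bar x$ be the midpoint of its horizontal range. Record the strip, the endpoints and the range to precision $\alpha t$. One of the boundedly many resulting classes has probability at least $cq$. If $x_0,x_1,\bar x$ agree to within $10\alpha t$ in this class, a translation gives $\mathcal A(t)$.

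Otherwise, note that two disjoint crossings of the strip have $x_0,x_1,\bar x$ ordered in the same way. Reflect the class in the vertical axis and shift it by $w$. The three differences are approximately $w-2x_0$, $w-2x_1$ and $w-2\bar x$. They have different signs for all $w$ in an interval of length $4\alpha t$. For such $w$, every path of the class meets every path of its image. Alternating the two classes with step $\alpha t$ gives the long crossing.

*Step 2: an attached crossing.* Put
$$S_s=R(5s/4,s),\qquad V_s=R(4s,5s).$$
Let $\mathcal T(s)$ be the event that a vertical crossing of $S_s$ is connected within $V_s$ to the top of $V_s$.

Suppose $\mathcal D(24s)$ has probability at least $q$ and $s$ is not good. If $c_3$ is small in terms of $q$, Step 1 gives arms at $t=s$ and $t=3s$. Glue $\mathcal A(s)\pm(s/32,0)$ with $\mathcal A(3s)+(0,2s)$.

The large arm starts between the two small ones. It either meets one of them or crosses $S_s$ between them. So $\mathcal T(s)$ has probability at least some $\tau(q)>0$.

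*Step 3: reaching the centre.* Let $\mathcal W(s,u)$ be the event that $\Lambda_u$ is connected within $V_s$ to the top of $V_s$. Note that $\mathcal T(u/4)\subset\mathcal W(u/4,u)$. A rotation of $\mathcal W(s/4,u)$ connects $\Lambda_u$ within $S_s$ to the left side of $S_s$.

Let $s\ge u$. Suppose $\mathcal T(s)$ has probability at least $\tau$, and $\mathcal W(s/4,u)$ has probability at least $w$. We claim that $\mathcal W(s,u)$ has probability at least $\tau/3$, unless $s$ is good. Here $c_3$ must be small in terms of $\tau$ and $w$.

If the claim fails, then with probability at least $\tau/3$ the attached crossing passes on one specified side of $\Lambda_u$, say the left. Glue this event with its reflection in the horizontal axis and with the rotated $\mathcal W(s/4,u)$. Both crossings meet the path to the left side. So $V_s$ is crossed vertically with probability at least $c(\tau,w)$. Since $V_s$ is taller than it is wide, further gluing makes $s$ good.

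The lower bound $\tau/3$ does not depend on $w$. This is what allows iteration.

*Step 4: induction.* Put $N=n/32$, and use the scales $4^{-i}N$. A union bound shows that $\mathcal D(24N)$ and $\mathcal D(6N)$ have probability at least $cp$. If $N$ is good, gluing finishes the proof. Otherwise $\mathcal T(N)$ has probability at least $\tau_0=\tau(cp)$ under some fixed $P_{j_0}$.

We prove by downward induction on $u$ that
$$P_{j_0}(\mathcal W(N,u))\ge\tau_0/3,\tag{3.1}$$
as long as $u\ge s_0/4$ and no scale in $[u/4,N]$ is good. This is immediate for $u=4N$.

Assume (3.1) for $4u$. The resulting path realizes $\mathcal D(24s)$ for every scale $u/4\le s\le N/16$. So $\mathcal D(24s)$ has probability at least a fixed $q=q(p)$ at all scales from $u/4$ to $N$.

Apply Steps 2 and 3 at the increasing scales $u/4,u,\dots,N/4$. They show that $\mathcal W(N/4,u)$ has probability at least $\tau(q)/3$. Now apply Step 3 at scale $N$, with the original bound $\tau_0$ under $P_{j_0}$. This proves (3.1). The constants $q,\tau(q),\tau_0$ do not depend on $u$, so a single $c_3$ suffices.

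*Step 5: closing.* The induction must meet a good scale $s\ge s_0/16$. Under i), a scale comparable to $s_0$ is good by gluing. Under ii), (3.1) cannot hold for $u\le s_0$.

Take the largest good scale $s$. If $s$ is comparable to $N$, gluing gives $\mathcal H(n)$. Otherwise (3.1) holds with $u=16s$. Glue this event, its reflection in the horizontal axis, and a circuit around $\Lambda_{16s}$ built from $\mathcal H(8s)$. This gives a vertical crossing of $V_N$, and one more gluing gives $\mathcal H(n)$. ∎

### 3.3 The smallest scale

*Proof of Lemma 2.5.* Put $s_0=J\epsilon$, and let
$$U=R(4s_0,\epsilon/4),\qquad U'=R(3s_0,\epsilon/8).$$
These rectangles have fixed shape and contain no grain.

With zero boundary values in $U$, either field is Gaussian. Its clusters are those of a loop soup of intensity $\frac12$ [20]. With probability at least an absolute constant, a single loop in $U$ surrounds $U'$. Lemma 2.1 b) proves the statement for clusters.

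For cuts, with probability at least $c$ the field $\psi'$ has a positive circuit in $U$ around $U'$, and $\chi$ has a negative one. Explore $\{\psi'<0\}$ and $\{\chi>0\}$ from outside $U$. By Lemma 2.1 a), $b+\chi-\psi'$ is then dominated on $U'$ by $b+\Phi_1-\Phi_2$. Here $\Phi_1,\Phi_2$ are independent zero-boundary Gaussian fields in domains between $U'$ and $U$.

On $U'$, the field $b+\Phi_1-\Phi_2$ is $\sqrt2$ times a zero-boundary field, plus an independent function. With probability at least $\frac12$, this function is bounded by an absolute constant on $R(5s_0/2,\epsilon/16)$.

The zero-boundary field has a negative horizontal crossing of this rectangle with probability at least $c$, by the loop soup again. A Cameron–Martin shift of bounded norm absorbs the constant. A negative crossing for $b+\chi-\psi'$ gives the required cut by planar duality. ∎

## 4 The ultraviolet limit

We prove Proposition 2.2. We treat the torus and the plane together. In the plane we keep only the grains in $\Lambda$.

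### 4.1 Removing the discs

The grain values of $\chi$ form a discrete Gaussian vector. Its weight is $e^{-\frac12\phi\cdot C^{-1}\phi}$, and each coordinate lies in $a\mathbb Z$. We use the following inequality [14; 26, Section 4]: for such vectors, $\mathbb E\cos\chi(f)$ decreases when $C$ increases as a quadratic form. In particular the variance increases.

Put $\mathsf E(u)=\int|\nabla u|^2+m^2u^2$, and let $\bar u_i$ be the average of $u$ on the $i$-th circle. As $h\to0$, the matrix $C$ converges to $C^w$, where
$$q\cdot C^wq=\sup_u\Big[2\sum_iq_i\bar u_i-\mathsf E(u)\Big]\tag{4.1}$$
and $u$ is constant on each disc. Without this constraint, the supremum defines the covariance $\bar C$ of the circle averages of the massive free field.

**Lemma 4.1.** $(1-Cr^2/\epsilon^2)\,\bar C\le C^w\le\bar C$.

*Proof.* The upper bound is clear. Let $u$ be the unconstrained maximizer, so that $\mathsf E(u)=q\cdot\bar Cq$. In $B(x_i,\epsilon/2)$, its non-radial part solves $(m^2-\Delta)v=0$. By interior estimates, removing this part on $B(x_i,r)$, with a cut-off supported in $B(x_i,2r)$, is a change of energy norm squared at most $Cr^2\epsilon^{-2}\mathsf E_{B(x_i,\epsilon/2)}(u)$.

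On the disc, the radial part is a multiple of the Bessel function $I_0(m|x-x_i|)$. Replacing it by its boundary value costs at most $Cm^2r^2\mathsf E_{B(x_i,r)}(u)$.

The resulting $u'$ has the same circle averages as $u$. So its value in (4.1) is $\mathsf E(u)-\mathsf E(u'-u)$. Summing the costs proves the lemma. ∎

By the mean value property, $\bar C=I_0(mr)^2\hat C$. Here $\hat C_{ij}=G(x_i-x_j)$ for $i\ne j$, and $\hat C_{ii}=G((r,0))+o(1)$.

It suffices to prove convergence of Laplace transforms for the matrices $\theta\hat C$ with $\theta=1+O(r^2/\epsilon^2)$. The monotonicity above then gives convergence in law of $\chi(f)$. Lemma 2.1 d) upgrades this to Laplace transforms.

The factor $\theta$ can be absorbed by rescaling the field and replacing $\beta$ by $\beta\sqrt\theta$. Since $(\theta-1)\log\epsilon\to0$, this affects none of the estimates or limits below, and we suppress it.

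### 4.2 The flow equation for the coefficients

Set $T=2\epsilon^{-2}$. On the grain centres, put $\dot C_t=\dot G_t$ for $t\le\epsilon^{-2}$. For $\epsilon^{-2}<t\le T$, put $\dot C_t=\epsilon^2(\mathsf R+R_0\,\mathrm{Id})$, where
$$\mathsf R_{ij}=1_{i\ne j}\int_{\epsilon^{-2}}^\infty\dot G_s(x_i-x_j)\,ds$$
and the constant $R_0$ exceeds the row sums of $\mathsf R$. With $C_t=\int_0^t\dot C_s\,ds$, we have $\hat C=C_T+D\,\mathrm{Id}$ for some $D\to\infty$.

Integrate out the diagonal part. This replaces the constraint at a grain by the weight $\sum_{k\in\mathbb Z}\zeta^{k^2}e^{ik\beta\phi}$, where $\zeta=e^{-\beta^2D/2}\le CzT^{-\delta}$. By Jacobi's product formula, its logarithm is, up to a constant,
$$\sum_{n\ge1}\frac{(-1)^{n-1}}{n}\,\frac{2\zeta^n}{1-\zeta^{2n}}\cos n\beta\phi .\tag{4.2}$$
We regard the $n$-th term as $n$ coincident charges of equal sign.

Let $U_T$ be the sum of (4.2) over grains. In the continuum regularization, let $U_T=\pm V_T$ and $C_t=G_t$. In both cases, let $e^{U_t}$ be the convolution of $e^{U_T}$ with the Gaussian measure of covariance $C_T-C_t$. Expand
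$$U_t(\phi)=\sum_{n\ge1}\frac1{n!}\int v_t^{(n)}(\xi)\,e^{i\beta\sum_j\sigma_j\phi(x_j)}\,d\xi,\qquad \xi_j=(\sigma_j,x_j),\ \sigma_j=\pm1 .\tag{4.3}$$
On the lattice, spatial integrals mean $\epsilon^2\sum$. The flow equation is
$$v_t^{(n)}=\Gamma_{t,T}v_T^{(n)}-\frac{\beta^2}2\int_t^T\Gamma_{t,s}\sum_{\emptyset\ne I\subsetneq[n]}v_s(\xi_I)v_s(\xi_{I^c})\sum_{i\in I,\,j\notin I}\sigma_i\sigma_j\dot C_s(x_i-x_j)\,ds,\tag{4.4}$$
where
$$\Gamma_{t,s}=\exp\Big(-\frac{\beta^2}2\sum_{i,j}\sigma_i\sigma_j(C_s-C_t)(x_i-x_j)\Big)\le1 .$$
The kernels are translation invariant. In the plane, the cut-off $\Lambda$ enters only through the domain of integration in (4.3).

Put $\tau=\tau_t=t+m^2$ and
$$N_n(t)=\sup_{\xi_1}\int|v_t^{(n)}|\,d\xi_2\cdots d\xi_n .$$
For a neutral pair, insert the weight $\sqrt\tau\,|x_1-x_2|$ in this integral.

**Lemma 4.2.** *Uniformly in the cut-off and the volume, and for $m$ bounded below,*
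$$N_n(t)\le n^{n-2}A^{n-1}\,\tau\,(Bz\tau^{-\delta})^n .\tag{4.5}$$

*Proof.* We have $\|\dot C_t\|_1\le C\tau^{-2}$ and $\||x|\dot C_t\|_1\le C\tau^{-5/2}$. Each of the first two finite differences of $\dot C_t$, in a direction $y$, gains a factor $C\sqrt\tau|y|$ in the $L^1$ bound.

A neutral pair in (4.4) acts on $\dot C_s$ by such a difference, which supplies its weight. So the unweighted norm of the source in (4.4) is at most
$$C\tau^{-2}\sum_{k=1}^{n-1}\binom nk k(n-k)N_kN_{n-k}.\tag{4.6}$$

For $n=1$, (4.5) follows from $(C_T-C_t)(0)\ge\frac1{4\pi}\log(T/\tau)-C$. For a neutral pair, the weighted norm is at most
$$Cz^2\sqrt{\tau_t}\int_t^\infty\tau_s^{-1/2-2\delta}\,ds\le C'z^2\tau_t^{1-2\delta},$$
because $\delta>\frac14$.

For charged pairs and for triples, we claim $\Gamma_{t,s}\le C(\tau_t/\tau_s)^{1-\delta}$. If all signs agree, this follows from $\dot C\ge0$. For signs $(+,+,-)$, put
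$$\Upsilon(x)=(C_s-C_t)(0)-(C_s-C_t)(x).$$
Up to bounded errors, $\Upsilon$ is non-negative, increases with $|x|$, and satisfies $\Upsilon(2x)\le\Upsilon(x)+C$. Hence
$$\Upsilon(x_1-x_2)\le\Upsilon(x_1-x_3)+\Upsilon(x_2-x_3)+C,$$
which gives the claim. With this factor, the integral of (4.6) converges for $n=2,3$ and gives (4.5).

For $n\ge4$, use $\Gamma\le1$ and the identity
$$\sum_{k=1}^{n-1}\binom nk k^{k-1}(n-k)^{n-k-1}=2(n-1)n^{n-2}.$$
Integration in $s$ contributes $(n\delta-1)^{-1}$. Since $(n-1)/(n\delta-1)$ is bounded, the induction closes for large $A$.

Finally, the terminal kernels from (4.2) have norm at most $Cn!\,\zeta^n\epsilon^{-2}$. They obey (4.5) with room to spare if $B$ is large. To propagate them, use $n\delta>1$ for $n\ge4$, and the bound on $\Gamma$ for $n=2,3$. ∎

### 4.3 Proof of Proposition 2.2

Choose $t_0$ with $eABz\tau_{t_0}^{-\delta}\le\frac12$. By Lemma 4.2, the series (4.3) converges for $t\ge t_0$ at finite cut-off. It solves the flow equation, and equals $U_t$ by Itô's formula, as in [8]. Subtracting the constant from the neutral pairs gives, uniformly in the cut-off,
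$$|U_{t_0}(\phi)-U_{t_0}(0)|\le C(1+\operatorname{Lip}\phi).\tag{4.7}$$

*Convergence of the coefficients.* We have
$$G((r,0))-G_T(0)=-\frac1{2\pi}\log\frac{re^{\gamma_E/2}}2-\frac1{4\pi}\log T+o(1).$$
So (2.1) makes the lattice coefficient $v_t^{(1)}$ converge to the same limit as the continuum coefficient for $\bar\nu$.

For fixed $n$, iterating (4.4) expresses $v^{(n)}$ as a finite sum of integrals over scales. Every scale integral in Lemma 4.2 converges with a positive power to spare. The same induction therefore bounds the part in which some scale exceeds $S$ by $O(S^{-c})$. This part includes the terminal kernels with $n\ge2$.

On the lattice, the remaining part is a Riemann sum for the corresponding continuum expression. By (4.5), we may sum over $n$. Hence $U_{t_0}(\phi)-U_{t_0}(0)$ has the same limit in both regularizations.

*Laplace transforms.* By a Gaussian shift, the lattice Laplace transform is
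$$e^{\frac12(f,\hat Cf)}\ \frac{\mathbb E\,e^{U_{t_0}(W_{t_0}+\hat Cf)}}{\mathbb E\,e^{U_{t_0}(W_{t_0})}},$$
where $(\hat Cf)_i=\epsilon^2\sum_j\hat C_{ij}f(x_j)$. The continuum formula is analogous.

The functions $\hat Cf$ converge uniformly to $Gf$, with bounded Lipschitz constants. The field $W_{t_0}$ is smooth, and its Lipschitz constant on the interaction region has Gaussian tails. Dominated convergence, justified by (4.7), proves a) for $\chi$ and the existence of the continuum measures for both signs. The same argument with varying $m$ proves continuity.

On the torus, the grain vector of $\psi$ has the law of $b+\chi$ tilted by $e^{-\tilde m^2b\chi(1)}$, where $\tilde m^{-2}=\epsilon^2\sum_jC_{ij}$. Lemma 4.1 gives $\tilde m\to m$. The same shift and tilt relate $\nu_L^m$ to $\bar\nu_L^m$. This proves a) for $\psi$.

*Large mass.* If $m$ is large, we may take $t_0=0$. Then the variance of $\varphi(f)$ is $(f,Gf)+U_0''(0)[u,u]$, where $u=Gf$. For neutral pairs, use
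$$\|u-u(\cdot+y)\|_2^2\le2|y|\,\|u\|_2\|\nabla u\|_2 .$$
For the other terms, use Cauchy–Schwarz. By (4.5), uniformly in $L$,
$$|U_0''(0)[u,u]|\le Czm^{-2\delta}\big(m^2\|u\|_2^2+m\|u\|_2\|\nabla u\|_2\big)\le Czm^{-2\delta}(f,Gf).$$
This proves b).

*Zero boundary values.* Restricting the supremum in (4.1) to functions that vanish outside $\Lambda_n$ shows that the covariance with zero boundary values is at most $\bar C$. Monotonicity of the variance and convergence in the plane prove c). ∎
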